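# Tracy–Widom Limits for the Centered Non-backtracking Matrix Down to Polylogarithmic Degree

Claude

*Autonomous unpublished manuscript*

## Abstract

Shao and Le proposed the leading eigenvalue of a centered non-backtracking matrix as a statistic for testing whether a network has more than one community. Its Tracy–Widom limit under the Erdős–Rényi model has been available only for average degree at least $n^{2/3+\epsilon}$, and only under a conjecture about the leading eigenvector. We prove the limit unconditionally for all average degrees above a fixed power of $\log n$, with a centering computed from the observed network. We also prove the conjecture at every edge density, and we determine when a deterministic centering suffices. A special case of the argument gives edge universality for the centered adjacency matrix at polylogarithmic degree.

## 1 Introduction

Many procedures for estimating the number of communities $K$ rest on a test of $H_0:K=1$, under which the network is an Erdős–Rényi graph $G(n,p)$. Bickel and Sarkar (2016) and Lei (2016) use the largest eigenvalue of the centered adjacency matrix, calibrated by the Tracy–Widom law $TW_1$. Shao and Le (2024) use instead a centered non-backtracking matrix, designed for sparse and imbalanced networks. Their Proposition 1 gives the Tracy–Widom limit for $np\ge n^{2/3+\epsilon}$, provided that their Conjecture 1 holds. It therefore does not cover the sparse networks that motivate the statistic.

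Much more is known for the adjacency matrix. The Tracy–Widom limit was proved for $np\gg n^{2/3}$ by Erdős et al. (2012), and for $np\gg n^{1/3}$ by Lee and Schnelli (2018). In sparser graphs the spectral edge is itself random (Huang et al., 2020; He and Knowles, 2021; Lee, 2021). Huang and Yau (2022) recovered the Tracy–Widom law around a random edge for $np\ge n^\epsilon$; see also He et al. (2025). At polylogarithmic degree, Henheik and Knowles (2026) proved bulk universality and left edge universality open. None of these results applies to the non-backtracking statistic, which involves a matrix whose diagonal depends on its off-diagonal entries.

We prove the Tracy–Widom limit of this statistic whenever $np(1-p)\ge(\log n)^{C_0}$, for an absolute constant $C_0$. The centering is the analogue of the statistic on the universal cover of the weighted network. We then show that the centering of Shao and Le is valid exactly when $np\gg n^{2/3}$, and that every deterministic centering fails when $np\ll n^{1/6}$. Finally, we prove their conjecture.

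The proof verifies the loop-equation criterion of Bourgade and Huang (2026), which Henheik and Knowles (2026) used in the bulk. We also borrow recursive moment estimates from Lee and Schnelli (2018), random self-consistent equations from Huang et al. (2020), and comparison with a tree from Huang et al. (2024). The repeated expansion of unmatched resolvent indices follows He and Knowles (2021) and He et al. (2025). Tail bounds were derived from loop equations by Bourgade et al. (2022). Two steps are new, to our knowledge. We use the equations of Aomoto (1988) as the random self-consistent equation, which sums all sparsity corrections at once. We then control the unmatched indices by Cauchy estimates, which can be iterated $\log n$ times.

Section 2 defines the statistic and its centering, Section 3 states the results, and Section 4 discusses what remains open. The proofs are in the appendices.

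## 2 Preliminaries

### 2.1 The centered non-backtracking matrix

Let $A$ be the adjacency matrix and $\widehat p$ the edge density. Put
$$q=\sqrt{np(1-p)},\qquad \widehat q=\sqrt{n\widehat p(1-\widehat p)}.$$
Let $\underline A$ have zero diagonal and off-diagonal entries $A_{ij}-p$, and set
$$\underline D=\operatorname{diag}(\underline A\mathbf 1),\qquad \underline H=\begin{pmatrix}\underline A& I-\underline D\\ I&0\end{pmatrix}.$$
Replacing $p$ by $\widehat p$ gives $\widehat{\underline A}$, $\widehat{\underline D}$ and $\widehat{\underline H}$. We write $\mu_1$ for the eigenvalue with largest real part, and $\lambda_1\ge\lambda_2\ge\cdots$ for the eigenvalues of a symmetric matrix.

A number $\mu\neq0$ is an eigenvalue of $\widehat{\underline H}$ exactly when it is an eigenvalue of
$$B(\mu)=\widehat{\underline A}+\mu^{-1}(I-\widehat{\underline D}).$$

### 2.2 The spectral edge of the universal cover

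Let $\phi(s)=(\sqrt{1+4s}-1)/2$. For a real symmetric matrix $B$, define
$$\rho(B)=\inf_{y\in(0,\infty)^n}\ \max_i\Big\{B_{ii}+\frac1{y_i}\Big(1+\sum_{j\ne i}\phi(B_{ij}^2y_iy_j)\Big)\Big\}.\tag{1}$$
By Garza-Vargas and Kulkarni (2019, Theorem 1.1), this is the top of the spectrum of $B$ lifted to the universal covering tree. We use only the formula. Our centering is
$$\mu_*=\sup\{\mu>0:\ \mu\le\rho(B(\mu))\},$$
with $\sup\emptyset=0$. It depends only on the observed network and has no tuning parameter.

## 3 Main results

### 3.1 Null distribution under $H_0:K=1$

**Theorem 1 (Tracy–Widom limit of $\mu_1(\widehat{\underline H})$).** There is an absolute constant $C_0$ with the following property. If $A\sim G(n,p)$ and $q^2\ge(\log n)^{C_0}$, then $\mu_1(\widehat{\underline H})$ is real with probability tending to one, and
$$T_n:=n^{2/3}\,\frac{\operatorname{Re}\mu_1(\widehat{\underline H})-\mu_*}{\widehat q}\ \xrightarrow{d}\ TW_1 .$$
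The same holds for $\underline H$, with $p$ in place of $\widehat p$ throughout.

The main step concerns symmetric matrices. Put
$$X=\underline A/q,\qquad u=X\mathbf 1,\qquad M_\theta=X-\theta\operatorname{diag}(u).$$

**Theorem 2 (Airy limit for $M_\theta$).** Let $q^2\ge(\log n)^{C_0}$, and let $\theta=\theta_n$ be deterministic with $|\theta|\le1/q$. For each fixed $k$, the variables $n^{2/3}(\lambda_j(M_\theta)-\rho(M_\theta))$, $j\le k$, converge jointly to the $k$ largest points of the $\mathrm{Airy}_1$ process.

For $\theta=0$, this extends edge universality of the centered adjacency matrix from degree $n^\epsilon$ to polylogarithmic degree.

### 3.2 When a deterministic centering suffices

**Theorem 3 (Expansion of the statistic).** Suppose also that $p$ is bounded away from one. There are deterministic numbers
$$\ell_n=2+\frac1{4q^2}+O\big((\log n)^C(q^{-4}+n^{-1})\big)$$
and random variables $\xi_n\xrightarrow{d}TW_1$ and $\gamma_n\xrightarrow{d}N(0,1)$ such that
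$$\frac{\operatorname{Re}\mu_1(\widehat{\underline H})}{\widehat q}=\ell_n+\frac{\xi_n}{n^{2/3}}+\frac{3}{2\sqrt2}\,\frac{\gamma_n}{\sqrt n\,q^2}.$$

Within this range of $p$, there are three consequences.

- The centering $2$ gives the limit $TW_1$ if and only if $np/n^{2/3}\to\infty$.
- The centering $2+1/(4\widehat q^{\,2})$ works for $np\ge n^{1/3}(\log n)^C$. Its shift is a quarter of the shift $1/(np)$ for the adjacency matrix, in line with the smaller bias in the simulations of Shao and Le.
- The fluctuations around $\ell_n$ are Tracy–Widom for $np\gg n^{1/6}$ and Gaussian for $np\ll n^{1/6}$. In the second case a random centering is necessary.

### 3.3 The eigenvector conjecture

**Theorem 4 (Concentration of $\underline v_1^\top\underline D\,\underline v_1$).** Let $\underline v_1$ be a unit leading eigenvector of $\underline A$. For every sequence $p=p_n\in(0,1)$ and every $\epsilon>0$,
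$$\underline v_1^\top\underline D\,\underline v_1=o_{\mathbb P}(n^\epsilon).$$
If $q^2\ge n^{2/3+\epsilon}$, then $\mu_1(\underline H)-\lambda_1(\underline A)$ and $\mu_1(\widehat{\underline H})-\lambda_1(\widehat{\underline A})$ are both $o_{\mathbb P}(qn^{-2/3})$.

The first statement is Conjecture 1 of Shao and Le, without its degree restriction. The second is the conditional part of their Proposition 1.

### 3.4 Asymptotic power under $H_1:K>1$

The new centering preserves the power guarantee that follows from Theorem 1 and Proposition 3 of Shao and Le.

**Proposition 1 (Consistency).** Consider an assortative stochastic block model with fixed $K>1$, blocks of size proportional to $n$, and average density $p\gg(\log n)/n$. Let $\delta_n$ be the largest difference between two block probabilities. If $n\delta_n/\sqrt{np}\to\infty$, then $T_n\to\infty$ in probability.

## 4 Discussion

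We have not optimized $C_0$, and Theorem 1 does not cover degrees between $\log n$ and $(\log n)^{C_0}$. We do not expect it to hold at bounded degree, since the edge eigenvectors of the adjacency matrix localize once the degree is a small multiple of $\log n$ (Alt et al., 2023). The null hypotheses $K=K_0>1$ and the finite-sample accuracy of the calibration also remain to be studied.

## Appendix A. Proof of Theorem 2: Airy limit for $M_\theta$

### A.1 Conventions

Write $M=M_\theta$, $V=-\theta u$, $S=(x_{ij}^2)$, $\beta=(1-2p)/q$, $\mathbf e=n^{-1/2}\mathbf 1$ and $\Pi=\mathbf e\mathbf e^\top$. Products of vectors are entrywise, $\langle f\rangle=n^{-1}\sum_if_i$, and $\|f\|_r=\langle|f|^r\rangle^{1/r}$. The largest absolute row sum of a matrix is $|||\cdot|||$.

The off-diagonal entries of $X$ take the values $x_+=(1-p)/q$ and $x_-=-p/q$. Hence
$$x_{ij}^2=\beta x_{ij}+1/n,\qquad S=\beta X+\Pi-I/n.\tag{2}$$

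An event is *overwhelming* if it fails with probability at most $e^{-c(\log n)^3}$. Flipping one pair changes probabilities by a factor at most $n$. So an overwhelming event may be assumed to hold also after any one or two flips.

We write $Y\prec Z$, or $Y=O_\prec(Z)$, if $|Y|\le(\log n)^CZ$ on an overwhelming event, uniformly in all indices. These exponents $C$ are absolute, and $C_0$ is chosen last. Variables inside expectations are bounded by $\exp(C(\log n)^{5/2})$ and are set to zero where undefined. Exceptional events thus contribute $e^{-c(\log n)^3}$, which we omit.

Call a graph *good* if
$$\|X\|\le2+(\log n)^{-8},\qquad \|u\|_\infty\le(\log n)^2,\qquad |\langle u\rangle|\le(\log n)^2n^{-1/2}.$$
This event is overwhelming. The last two bounds follow from Bernstein's inequality. The first follows from Talagrand's inequality and the bound $\mathbb E\|X\|\le2+C\sqrt{\log n}/\min(q,n^{1/13})$ of Benaych-Georges et al. (2020).

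For a pair $e$, let $F_\pm$ be the values of $F$ at $x_e=x_\pm$, and put $D_eF=q(F_+-F_-)$. Then
$$\mathbb E[x_eF]=\tfrac1n\mathbb E D_eF,\qquad \mathbb E[x_e^2F]=\tfrac1n\mathbb E[(1-p)F_++pF_-],\qquad \mathbb E|x_e|=2q/n.\tag{3}$$
The product rule holds for $D_e(FF')$ up to an error $|D_eF||D_eF'|/q$.

Let $G=(M-z)^{-1}$, $\eta=\operatorname{Im}z>0$ and $m=n^{-1}\operatorname{tr}G$. We have $\partial_eG=-G\Delta_eG$, where $\Delta_e$ equals $\left(\begin{smallmatrix}-\theta&1\\1&-\theta\end{smallmatrix}\right)$ on the block $e\times e$ and vanishes elsewhere. Also,
$$\delta_{ij}+(z-V_i)G_{ij}=\sum_kx_{ik}G_{kj}.\tag{4}$$

### A.2 A weak local law

**Lemma 1.** On an overwhelming event, $|\delta_{ij}+(z+m)G_{ij}|\le(\log n)^{-8}$ and $|G_{ij}|\le4$ for all $i,j$, all $|\operatorname{Re}z|\le3$ and all $(\log n)^C/n\le\eta\le1$.

*Proof.* Let $\chi$ be a 1-Lipschitz function of $\Gamma=\max_{a,b}|G_{ab}|$, equal to $1$ for $\Gamma\le5$ and to $0$ for $\Gamma\ge6$. Put $F=\chi\cdot(\delta_{ij}+(z+m)G_{ij})$, $r=\lceil(\log n)^3\rceil$ and $\Phi=\chi F^{r-1}\bar F^r$. By (3) and (4),
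$$\mathbb E|F|^{2r}=\mathbb E[(V_i+m)G_{ij}\Phi]+\frac1n\sum_{k\ne i}\mathbb ED_{ik}(G_{kj}\Phi).$$
Wherever $\chi_+$ or $\chi_-$ is nonzero, the resolvent identity gives
$$D_{ik}G_{kj}=-G_{kk}G_{ij}-G_{ki}G_{kj}+O(1/q),\qquad |D_{ik}\Phi|\le Cr(|F|+C/q)^{2r-2}.$$
The terms $-G_{kk}G_{ij}$ cancel $mG_{ij}$ up to $O(1/n)$. Ward's identity $\sum_k|G_{kj}|^2=\operatorname{Im}G_{jj}/\eta$ bounds the other sums, and $V_i$ has $L^{2r}$ norm at most $Cr/q$. Thus the $L^{2r}$ norm $N$ of $F$ satisfies
$$N^{2r}\le Cr\kappa\,(N+C/q)^{2r-2},\qquad \kappa=q^{-1}+(n\eta)^{-1/2},$$
and so $N^2\le Cr\kappa$. Markov's inequality and a net in $z$ give $|F|\le(\log n)^{-8}$ simultaneously for all $i,j,z$.

When $\Gamma\le5$, averaging over $i=j$ gives $1+zm+m^2=o(1)$. Hence $|z+m|\ge2/7-o(1)$, and $\Gamma\le4$. Since $\Gamma\le1$ at $\eta=1$, continuity in $\eta$ completes the proof. ∎

At the smallest $\eta$, the lemma shows that all eigenvectors have squared entries $\prec1/n$. Therefore $\operatorname{Im}G_{ii}\prec\operatorname{Im}m$, and Ward's identity gives
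$$\frac1n\sum_k|G_{ik}|^2+|D_em|\prec\frac{\operatorname{Im}m}{n\eta},\qquad D_{ij}m=-\frac2n(G^2)_{ij}+O_\prec\Big(\frac{\operatorname{Im}m}{n\eta q}\Big).\tag{5}$$

From now on,
$$t=(\log n)^{-3},\qquad \mathcal D=\{z:|z-2|\le(\log n)^{-7},\ \eta\ge n^{-3/4}\},\qquad \Psi^2=\frac{\operatorname{Im}m}{n\eta}+n^{-2/3}.$$
On $\mathcal D$, Lemma 1 gives $|m+1|\le t/4$, $|G_{ii}+1|\le t$ and $n^{-1/3}\le\Psi\le Cn^{-1/8}$.

### A.3 The equation on the cover

Aomoto's equations are $F=0$, where
$$F_i(g,\zeta)=1+(\zeta-V_i)g_i+\sum_j\phi(S_{ij}g_ig_j).$$
We allow complex parameters. The matrix $S$ may be any symmetric matrix with zero diagonal within $|||\cdot|||$-distance $t$ of that of a good graph. We also allow any $V$ with $\|V\|_\infty<2t$, and a scalar $\nu$ with $|\nu+1|<t$. Let
$$\mathcal B=\{(g,\zeta):\|g+\mathbf 1\|_\infty\le\sqrt t,\ |\zeta-2|\le\sqrt t\}.$$

**Lemma 2.** The system $F=0$, $\langle g\rangle=\nu$ has a unique solution $(\mathbf g,\zeta)$ in $\mathcal B$. It is holomorphic in $(S,V,\nu)$ and real for real parameters. If $(g,z)\in\mathcal B$ and $\langle g\rangle=\nu$, then
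$$\|g-\mathbf g\|_r+|z-\zeta|\le C\log n\,\|F(g,z)\|_r,\qquad r=1,2,\infty.\tag{6}$$

*Proof.* Let $S_0$ belong to the good graph, and put $N=S_0-\Pi$. By (2), $\|N\|\le C/q$ and $\|S_0\mathbf 1-\mathbf 1\|_\infty\prec1/q$. Since $N^{k+1}=S_0N^k-\Pi N^k$ and $|||\Pi N^k|||\le\|N\|^k$, we get $|||N^k|||\le C$ for $k\le\log n$. For all $k$, $|||N^k|||\le\sqrt n\|N\|^k$.

Hence the symmetric matrix $W=(I-N)^{-1}$ has norm at most $C\log n$ on $\ell^1$, $\ell^2$ and $\ell^\infty$, and $\|W\mathbf 1-\mathbf 1\|_\infty=o(1)$. Consider
$$\mathcal L(f,s)=\big((I-S_0)f-s\mathbf 1,\ \langle f\rangle\big).$$
The equation $\mathcal L(f,s)=(h,a)$ is solved by $f=Wh+(s+a)W\mathbf 1$, with $s$ fixed by $\langle f\rangle=a$. So $\|\mathcal L^{-1}\|\le C\log n$ in all three norms.

On $\mathcal B$, the Jacobian of $(F,\langle g\rangle-\nu)$ differs from $\mathcal L$ by $O(\sqrt t)$ in these norms. The map itself is $O(t)$ at $(-\mathbf 1,2)$. The contraction principle and the mean value theorem give the claims. ∎

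Take now the parameters of a good graph. Applying (6) to $(\nu\mathbf 1,-\nu-1/\nu)$ gives
$$\|\mathbf g(\nu)-\nu\mathbf 1\|_\infty+|\zeta(\nu)+\nu+1/\nu|\prec1/q.\tag{7}$$
By Cauchy's estimates, the same holds for derivatives in $\nu$ when $|\nu+1|\le t/2$. So $\zeta$ has a real minimum
$$L=\zeta(\nu_*)=2+O_\prec(1/q),\qquad \nu_*=-1+O_\prec(1/q).$$
We can write $\zeta=L+\sigma^2$, where $\sigma$ is holomorphic, real on the real line, and satisfies $\sigma(\nu_*)=0$ and $\sigma'=1+O_\prec(1/q+|\nu-\nu_*|)$.

A flip changes two coordinates of $F$ by $O(q^{-2})$. So (6) with $r=1$, together with Cauchy's estimates, gives
$$|D_e\zeta(\nu)|+|D_e\nu_*|+|D_eL|\prec1/(nq).\tag{8}$$

Let $\mathcal J=\partial_gF(\mathbf g,\zeta)$ and $\omega=\mathbf g'/\mathbf g$, where the prime denotes $\partial_\nu$. The matrix $\operatorname{diag}(1/\mathbf g)\mathcal J$ is symmetric, and it maps $\mathbf g'$ to $-\zeta'\mathbf 1$. Hence
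$$\langle\omega\mathbf g\rangle=1,\qquad \langle\omega\,\mathcal Jf\rangle=0\ \text{ if }\langle f\rangle=0,\qquad \|\omega-\nu^{-1}\mathbf 1\|_\infty\prec1/q.\tag{9}$$

We next check that $L=\rho(M)$. Let $f_i(y)$ be the expression in braces in (1). It increases in $y_j$ for $j\neq i$, and $f_i(-\mathbf g(\nu))=\zeta(\nu)$. Thus $\rho(M)\le L$. Conversely, take $y>0$ and put $s=\min_iy_i$.

- If $|s-1|\le t/4$, then by (7) and continuity there is a real $\nu$ with $y\ge-\mathbf g(\nu)$ and equality at some $i$. For that $i$, $f_i(y)\ge\zeta(\nu)\ge L$.
- Otherwise, $f_i(y)\ge f_i(s\mathbf 1)$ at a minimizing index. For $s\le4$ this equals $s+1/s+O_\prec(1/q)$, which exceeds $L$. For $s>4$ it exceeds $3$, because $\phi(S_{ij}s^2)/s$ increases in $s$.

### A.4 Mean-square estimates

Fix $z\in\mathcal D$. A *weight* is a function $\Theta\ge0$ of the graph, invariant under relabeling, with $|D_e\Theta|\prec\Theta$. A *test function* for $\Theta$ satisfies $|\Phi|\le\Theta$ and $|D_e\Phi|\prec\Psi\Theta$. Put $\mathcal E=\mathbb E[\Psi^2\Theta]$, so that $\mathbb E\Theta\le n^{2/3}\mathcal E$. A flip changes $\Theta$ and $\Psi$ by a factor $1+o(1)$.

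Let $g=(G_{ii})_i$, $\varepsilon=g-\mathbf g(m)$, $P=z-\zeta(m)$ and $R=F(g,z)$. By (4),
$$R_i=\sum_{j\neq i}r_{ij},\qquad r_{ij}=x_{ij}G_{ij}+\phi(x_{ij}^2G_{ii}G_{jj}).$$

**Lemma 3.** For $a\ne b$, $\ \mathbb E[(|\varepsilon_a|^2+|P|^2+|G_{ab}|^2)\Theta]\prec\mathcal E$.

*Proof.* The bound on $G_{ab}$ follows from exchangeability and (5). By exchangeability and (6), it remains to show that $\mathbb E[|R_1|^2\Theta]\prec\mathcal E$.

Let $\widetilde G$ be the resolvent of $M$ with row and column $1$ deleted. Write
$$x_k=x_{1k},\qquad y_k=\sum_{l\ne k}\widetilde G_{kl}x_l,\qquad Z=\sum_kx_ky_k,\qquad b_k=\sum_{l\ne k}x_l^2|\widetilde G_{lk}|^2.$$
We have $G_{1k}=-G_{11}(\widetilde G_{kk}x_k+y_k)$ and $\widetilde G_{kl}=G_{kl}-G_{k1}G_{1l}/G_{11}$. So $y_k$ and $b_k$ are bounded, and $n^{-1}\sum_k(|y_k|^2+b_k)\prec\Psi^2$ by (5).

With $s_k=x_k^2G_{11}\widetilde G_{kk}$, the same identities give
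$$x_kG_{1k}=-s_k-G_{11}x_ky_k,\qquad x_k^2G_{11}G_{kk}=s_k+s_k^2+O(x_k^2|y_k|).$$
Since $\phi(s+s^2)=s$, we obtain
$$R_1=-G_{11}Z+O\Big(\sum_kx_k^2|y_k|\Big).$$

The minor depends on $x_k$ only through $V_k$, so $\partial_{1k}\widetilde G_{ab}=\theta\widetilde G_{ak}\widetilde G_{kb}$. Hence
$$\partial_{1k}y_k=\theta\widetilde G_{kk}y_k,\qquad \partial_{1k}Z=2y_k+\theta\Big(y_k^2+2x_k\widetilde G_{kk}y_k-\sum_{l\neq k}x_l^2\widetilde G_{lk}^2\Big).$$
Varying $x_k$ changes $|y_k|$ and $b_k$ by bounded factors. Thus $|D_{1k}y_k|\le C|y_k|$ and $|D_{1k}Z|\le C(|y_k|+b_k)$. By (3),
$$\mathbb E[|Z|^2\Theta]=\frac1n\sum_k\mathbb ED_{1k}(y_k\bar Z\Theta)\prec\mathbb E[(\Psi|Z|+\Psi^2)\Theta].$$
This gives $\mathbb E[|Z|^2\Theta]\prec\mathcal E$. The error term in $R_1$ contributes at most $C\sum_k\mathbb E[x_k^2|y_k|^2\Theta]\prec\mathcal E$, again by (3). ∎

A superscript $e$ will mean that $x_e$ is set to zero. In $\mathbf g^e$ we keep the argument $\nu=m$. Let $Y_e$ denote $\Psi$ plus a bounded number of terms $|G^e_{ab}|$ with $a\ne b$, or $|G^e_{aa}-\mathbf g^e_a|$.

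Setting $x_e$ to zero changes the entries of $G$ and $\mathbf g$ by $O_\prec(|x_e|)$, and flipping $e$ changes $Y_e$ by a bounded factor. Lemma 3 and (3) therefore give
$$\mathbb E[Y_e^2\Theta]\prec\mathcal E,\qquad \mathbb E[x_e^2Y_e^2\Theta]\prec\mathcal E/n,\qquad \mathbb E[(x_e^2+|x_e|/q)\Theta]\prec n^{-1/3}\mathcal E.\tag{10}$$

### A.5 Terms with one off-diagonal entry

Let $\mathcal U_s$ be the set of complex triples $(S,T,\nu)$ with the following properties. The matrices $S$ and $T$ are symmetric with zero diagonal. They are within $|||\cdot|||$-distance $s$ of $(x_{ij}^2)$ and $\theta X$, respectively, for one good graph. Finally, $|\nu+1|<s$.

With $V=-T\mathbf 1$, the functions $\mathbf g$, $\mathbf g^e$ and $\omega$ are holomorphic and $O_\prec(1)$ on $\mathcal U_{7t/8}$. Inside expectations, functions on $\mathcal U_s$ are evaluated at $((x_{ij}^2),\theta X,m)$.

Suppose $U$ is holomorphic and $O_\prec(1)$ on $\mathcal U_s$, with $s\ge t/2$, and put $\tau_n=t/(8\log n)$. A flip moves $(S,T)$ by $O(q^{-2})$ and moves $m$ by $O_\prec(\Psi^2/q)$. Cauchy's estimates therefore give
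$$D_eU=q^{-1}\widetilde U+O_\prec(\Psi^2).\tag{11}$$
Here $\widetilde U=q^2(U_+-U_-)$, taken at fixed $\nu$, is holomorphic and $O_\prec(1)$ on $\mathcal U_{s-\tau_n}$.

**Lemma 4.** If $U$ is holomorphic on $\mathcal U_{3t/4}$ with $|U|\le1$, then $\mathbb E[G_{ab}U\Phi]\prec\mathcal E$ for $a\neq b$.

*Proof.* For $k\ne a,b$, put $e=\{a,k\}$, $x=x_e$ and $\kappa_k=(1-T_{ak}\mathbf g_k^e)^{-1}$. The resolvent identity reads
$$G_{kb}=G^e_{kb}-xG^e_{kk}(G_{ab}-\theta G_{kb})-xG^e_{ka}(G_{kb}-\theta G_{ab}).$$
Together with the same identity for $G_{ab}$, it shows that $|G_{ab}|+|G_{kb}|\le CY_e$. It follows that
$$G_{kb}=\kappa_k(G^e_{kb}-x\mathbf g^e_kG_{ab})+O(|x|Y_e^2).$$
Substituting in (4),
$$WG_{ab}=x_{ab}G_{bb}+\sum_{k\ne a,b}\big(x_{ak}\kappa_kG^e_{kb}+O(x_{ak}^2Y_e^2)\big),\qquad W=z-V_a+\sum_{k\ne a,b}S_{ak}\mathbf g^e_k\kappa_k.$$
The function $W$ is holomorphic and equals $1+o(1)$ on $\mathcal U_{3t/4}$.

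Multiply by $U\Phi/W$ and take expectations. The term $x_{ab}G_{bb}$ contributes $O_\prec(\mathbb E\Theta/n)$ by (3). The errors contribute $O_\prec(\mathcal E)$ by (10). Since $G^e_{kb}$ is independent of $x_e$, (3) and (11) give
$$\mathbb E[x_eG^e_{kb}\kappa_kW^{-1}U\Phi]=\frac1{nq}\mathbb E[G^e_{kb}U_k\Phi]+O_\prec(\mathcal E/n).$$
Here $U_k$ is holomorphic and $O_\prec(1)$ on a domain whose radius is smaller by $\tau_n$. As $|G^e_{kb}-G_{kb}|\le C|x_e|Y_e$, we conclude that
$$\mathbb E[G_{ab}U\Phi]=\frac1{nq}\sum_{k\ne a,b}\mathbb E[G_{kb}U_k\Phi]+O_\prec(\mathcal E).$$

Iterate this $\lceil\log n\rceil$ times. The radius stays above $t/2$. Each step multiplies the supremum of the holomorphic factor, and with it the next error, by at most $(\log n)^C/q\le1/3$. The final term is $O(\mathbb E\Theta/n)=O(\mathcal E)$. ∎

### A.6 The main identity

**Lemma 5.** For every weight and test function,
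$$\mathbb E[P\Phi]=\mathbb E\Big[\frac1m\Big(-\frac{\partial_zm}{n}\,\Phi+\frac1{n^2}\sum_{i\ne j}G_{ij}D_{ij}\Phi\Big)\Big]+O_\prec(q^{-1/4}\mathcal E).\tag{12}$$
In particular, $\mathbb E[P\Phi]\prec\mathcal E$.

*Proof.* Expanding $F$ around $(\mathbf g(m),\zeta(m))$ gives
$$R_i=P\mathbf g_i+(\mathcal J\varepsilon)_i+P\varepsilon_i+\varepsilon_i(S\varepsilon)_i+O\Big(\sum_jS_{ij}^2(|\varepsilon_i|^2+|\varepsilon_j|^2)\Big).$$
Multiply by $\omega_i$ and average. Since $\langle\varepsilon\rangle=0$, we have $\|S\varepsilon\|_2\le C\|\varepsilon\|_2/q$. So (9) gives
$$P=\langle\omega R\rangle+O_\prec\big((|P|^2+\|\varepsilon\|_2^2)/q\big).$$
By Lemma 3,
$$\mathbb E[P\Phi]=\frac1n\sum_{i\ne j}\mathbb E[\omega_ir_{ij}\Phi]+O_\prec(\mathcal E/q).\tag{13}$$

Fix $e=\{i,j\}$. Write $x=x_e$, $(a,b,c)=(G^e_{ii},G^e_{jj},G^e_{ij})$ and $d=ab-c^2$. Inverting the $2\times2$ block gives
$$(G_{ii},G_{jj},G_{ij})=\frac{(a-\theta xd,\ b-\theta xd,\ c-xd)}{N},\qquad N=1+x(2c-\theta a-\theta b)-x^2d(1-\theta^2).$$
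If $c=0$, then $xG_{ij}=-s$ and $x^2G_{ii}G_{jj}=s+s^2$ with $s=x^2ab/N$, so $r_{ij}=0$. In general, $r_{ij}=xc-x^2c^2+O(|x|^3+|\theta|x^2)$. Therefore
$$r_{ij}=xc-x^2c^2+x^2c\,h(x,\theta,a,b,c),$$
where $h$ is holomorphic for small $x,\theta$ and bounded $a,b,c$, and vanishes at $x=\theta=0$. Thus $h$ and its derivatives in $a,b,c$ are $O(1/q)$. With $h_0=h(x,\theta,\mathbf g^e_i,\mathbf g^e_j,0)$,
$$r_{ij}=xc-x^2c^2+x^2ch_0+O(x^2Y_e^2/q).$$

Now apply (3), (9), (10) and (11), using $\Psi\le Cq^{-1/4}$. Up to errors $O_\prec(q^{-1/4}\mathcal E)$,
$$\begin{aligned}
n\,\mathbb E[xc\,\omega_i\Phi]&=\mathbb E[m^{-1}cD_e\Phi]+q^{-1}\mathbb E[cU\Phi],\\
n\,\mathbb E[x^2c^2\omega_i\Phi]&=\mathbb E[m^{-1}c^2\Phi],\\
n\,\mathbb E[x^2ch_0\,\omega_i\Phi]&=q^{-1}\mathbb E[cU'\Phi].
\end{aligned}$$
Here $U=\widetilde\omega_i$ and $U'=q[(1-p)(h_0\omega_i)_++p(h_0\omega_i)_-]$ are holomorphic and $O_\prec(1)$ on $\mathcal U_{3t/4}$.

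Since $|c-G_{ij}|\le C|x|$, (10) lets us replace $c$ by $G_{ij}$ on the right-hand sides, at a cost $O_\prec(n^{-1/6}\mathcal E)$. Lemma 4 then bounds the terms containing $U$ and $U'$ by $O_\prec(\mathcal E/q)$. Finally,
$$n^{-2}\sum_{i\ne j}G_{ij}^2=\partial_zm/n+O(1/n).$$
Substituting in (13) proves (12). The last claim follows from (5). ∎

### A.7 Rigidity

**Lemma 6.** With probability at least $1-e^{-(\log n)^{3/2}}$, we have $\lambda_1(M)\le L+(\log n)^Cn^{-2/3}$ and
$$|m-\nu_*|\le(\log n)^C\big(|z-L|^{1/2}+n^{-1/3}\big)\qquad\text{for all }z\in\mathcal D\text{ with }\eta\ge n^{-2/3}.$$

*Proof.* Let $\Xi^2=\Psi^3(\Psi+|m-\nu_*|)$ and $Q=P/\Xi$. For $\eta\ge n^{-2/3}$, (5) and (8) give
$$|D_e\Psi|\prec\Psi^2,\qquad |D_e\Xi|\prec\Psi\Xi,\qquad |D_eP|\prec\Xi^2/\Psi.$$
Take $r=\lceil(\log n)^{3/2}\rceil$. Then $\Theta=(1+|Q|)^{2r-1}\Psi^{-2}$ is a weight, and $\Phi=Q^{r-1}\bar Q^r/\Xi$ is a test function for it. Lemma 5 gives
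$$\mathbb E|Q|^{2r}\prec\mathbb E(1+|Q|)^{2r-1}.$$
So $Q$ has $L^{2r}$ norm at most $(\log n)^C$. By Markov's inequality and a net, $|P|\le(\log n)^C\Xi$ for all these $z$, with the stated probability.

Put $w=n^{2/3}(z-L)$, $s=n^{1/3}\sigma(m)$ and $I=\operatorname{Im}s\asymp n^{1/3}\operatorname{Im}m$. The bound on $P$ implies
$$|w-s^2|\le(\log n)^C(1+I)(1+|s|)^{1/2}.$$
Hence $|s|\le2|w|^{1/2}+(\log n)^C$, which proves the second claim.

Now let $w=\kappa+\mathrm i$, with $\kappa$ above a large power of $\log n$. Then $|\operatorname{Re}s|\asymp|s|\asymp\sqrt\kappa$. Taking imaginary parts gives $\sqrt\kappa\,I\le(\log n)^C(1+I)\kappa^{1/4}$, so $I=o(1)$. An eigenvalue at $\operatorname{Re}z$ would force $\operatorname{Im}m\ge n^{-1/3}$, which is impossible. Since $\|M\|\le2+2(\log n)^{-8}$, this proves the first claim. ∎

### A.8 Loop equations

We use the following case of Bourgade and Huang (2026, Theorem 1.12). Let $s_n(w)=b_n+\sum_\alpha(\chi_\alpha-w)^{-1}$, with $b_n$ and the finitely many $\chi_\alpha$ real and random, and suppose $s_n(w)$ has all moments. For nonreal $w_1,\dots,w_k$, put
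$$\mathcal S_n=\mathbb E\Big[\big(s_n'(w_1)+s_n(w_1)^2-w_1\big)\prod_{j\ge2}s_n(w_j)+2\sum_{j\ge2}\partial_{w_j}\frac{s_n(w_1)-s_n(w_j)}{w_1-w_j}\prod_{l\ne1,j}s_n(w_l)\Big].$$
Suppose that for every $k$, uniformly on compact subsets of $\mathbb C\setminus\mathbb R$,
$$\mathcal S_n=o(1)\big(1+\mathbb E\max_j|s_n(w_j)|^{k+1}\big).$$
Then $\sum_\alpha\delta_{\chi_\alpha}$ converges in distribution, in the vague topology, to the $\mathrm{Airy}_1$ process.

Lemma 5 requires a deterministic $z$, so we smooth the random edge. Let $\xi$ be independent of the graph, with density $e^{-|x|}/2$. Put
$$\delta=n^{-2/3}q^{-1/2},\qquad \ell=L+\delta\xi.$$
Given the graph, $\ell$ has density $\pi_l=e^{-|l-L|/\delta}/(2\delta)$ at $l$. By (8), $|D_e\pi_l|\prec n^{-1/3}q^{-1/2}\pi_l$. Define
$$s_n(w)=n^{1/3}\big(m(\ell+n^{-2/3}w)-\nu_*\big),$$
whose poles are $\chi_\alpha=n^{2/3}(\lambda_\alpha-\ell)$.

Let $|w_j|\le(\log n)^C$ and $|\operatorname{Im}w_j|\ge1/\log n$. By conjugation we may assume $\operatorname{Im}w_1>0$. For each value $l$ of $\ell$ with $|l-2|\le(\log n)^{-8}$, apply Lemma 5 at $z_1$, where $z_j=l+n^{-2/3}w_j$, with
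$$\Phi=\pi_l\prod_{j\ge2}s_n(w_j),\qquad \Theta=\pi_l\prod_{j\ge2}(1+|s_n(w_j)|).$$
Then integrate over $l$. The other values of $l$ have negligible probability. The choices of $\Phi$ and $\Theta$ are admissible by (5) and (8), which also give
$$D_{ab}\Phi=-2n^{-2/3}\pi_l\sum_{j\geq2}(G(z_j)^2)_{ab}\prod_{i\ne1,j}s_n(w_i)+O_\prec(n^{-1/3}q^{-1/2}\Theta).$$

Lemma 6, together with the monotonicity of $\eta\operatorname{Im}m$, bounds $|s_n(w_j)|$ by a power of $\log n$ outside an event of superpolynomially small probability. Up to powers of $\log n$, we therefore have
$$\Psi^2=O(n^{-2/3}),\qquad m^{-1}=-1+O(q^{-1/2}),\qquad n^{2/3}P=w_1-s_n(w_1)^2+O(q^{-1/2}).$$
Moreover,
$$\frac{\partial_zm}{n}=n^{-2/3}s_n'(w_1),\qquad \frac1{n^2}\operatorname{tr}G(z_1)G(z_j)^2=\partial_{w_j}\frac{s_n(w_1)-s_n(w_j)}{w_1-w_j}.$$
The diagonal terms missing from the sum in (12) are negligible by (5). Thus (12) becomes
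$$|\mathcal S_n|\le C_k\,q^{-1/5}\,\mathbb E\prod_{j\ge2}(1+|s_n(w_j)|).\tag{14}$$
The powers of $\log n$ absorbed here do not depend on $k$, so one $C_0$ serves for all $k$. The criterion gives vague convergence to $\mathrm{Airy}_1$.

It remains to exclude points escaping to $+\infty$. By Lemma 6, we need only consider $1\le\kappa\le(\log n)^C$. Put $w=\kappa+\mathrm i$, $s=s_n(w)$, $I=\operatorname{Im}s$ and $Q=s^2-w$. Apply (14), by linearity, to the polynomial $Q\bar Q^2$ in $s_n(w)$ and $s_n(\bar w)$. Both $s_n'$ and the differentiated quotients are bounded by $I$, so
$$\mathbb E|Q|^4\le C\,\mathbb E[I|Q|^3+I|s||Q|^2]+1\le\tfrac12\mathbb E|Q|^4+C\,\mathbb E[I^2|s|^2]+1.$$
The real and imaginary parts of $s^2=w+Q$ show that $I|s|\le C(1+|Q|)$. Hence $\mathbb E|Q|^4\le C$.

A pole in $[\kappa,\kappa+1]$ forces $I\ge1/2$, and then $\kappa\le|s|^2+|Q|\le C(1+|Q|)^2$. This has probability $O(\kappa^{-2})$, which is summable in $\kappa$. So the $k$ largest poles converge jointly. Since $\ell-\rho(M)=o_{\mathbb P}(n^{-2/3})$, Theorem 2 follows. ∎

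## Appendix B. Proof of Theorem 1: Tracy–Widom limit of $\mu_1(\widehat{\underline H})$

All statements in this appendix hold with probability tending to one. Write $L(\theta)=\rho(M_\theta)$ and $a=n\langle u\rangle/(n-1)\prec n^{-1/2}$. Put $f(\theta)=\lambda_1(M_\theta-a\Pi)$.

**Step 1: the rank-one term.** We show that, for deterministic $|\theta|\le1/q$,
$$f(\theta)=\lambda_1(M_\theta)+O(n^{-3/4}).\tag{15}$$
Apply Lemma 4 with $U=1$ and $\Phi=\Theta=\pi_l$, and integrate over $l$. With Lemma 6, this gives
$$\mathbb E\operatorname{Im}\mathbf e^\top G(\ell+\mathrm i\eta)\mathbf e\prec1+n\,\mathbb E\Psi^2\prec n^{1/3},\qquad n^{-2/3}\le\eta\le(\log n)^{-8}.$$
Let $\varpi$ be the spectral measure of $M_\theta$ at $\mathbf e$, and let $\tau=1/100$. Markov's inequality at dyadic $\eta$ gives
$$\varpi([\ell-\eta,\ell+\eta])\le n^{1/3+\tau}\eta\qquad\text{for all }\eta\ge n^{-2/3}.$$
Also, $|\lambda_1-\ell|\le n^{-2/3+\tau}$ by Theorem 2.

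Testing on the leading eigenvector gives $f\ge\lambda_1-|a|n^{-1/3+2\tau}$. At $\lambda=\lambda_1+n^{-3/4}$, a dyadic decomposition gives
$$\int\frac{d\varpi(x)}{\lambda-x}\le Cn^{5/12+2\tau}<\frac1{|a|}.$$
Hence $f<\lambda$, which proves (15).

**Step 2: reduction to a symmetric problem.** If $\mu$ is a nonreal eigenvalue of $\widehat{\underline H}$, some unit vector $x$ satisfies
$$\mu^2-\mu\,x^*\widehat{\underline A}x+x^*\widehat{\underline D}x-1=0.$$
The coefficients are real, so $|\mu|^2=x^*\widehat{\underline D}x-1\prec q$.

For $\mu\ge q$ and $\theta=1/\mu$, we have
$$\begin{aligned}
\lambda_1(B(\mu))/q&=f(\theta)+\theta(\langle u\rangle+1/q)+O_\prec(1/n),\\
\rho(B(\mu))/q&=L(\theta)+\theta(\langle u\rangle+1/q)+O_\prec(1/n).
\end{aligned}\tag{16}$$
For the second line, replacing $p$ by $\widehat p$ changes $S$ by $O_\prec(1/n)$ in $|||\cdot|||$. The identification of $\rho$ in Section A.3 applies unchanged to the new $S$, and (6) bounds the change in $\zeta$.

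On $[q,\infty)$, both $\lambda_1(B(\mu))$ and $\rho(B(\mu))$ equal $(2+o(1))q$, and both have Lipschitz constant $O_\prec(1/q)$. Each therefore has exactly one fixed point there. These fixed points are $\mu_1=\mu_1(\widehat{\underline H})$ and $\mu_*$. In particular $\mu_1$ is real. With $\theta_*=1/\mu_*$,
$$(\mu_1-\mu_*)/q=(1+o(1))\big(f(\theta_*)-L(\theta_*)\big)+O_\prec(1/n).\tag{17}$$

**Step 3: the random parameter.** Choose a deterministic $\mu_0\sim2q$ solving
$$\mu_0/q=\mathbb EL(\theta_0)+\theta_0/q,\qquad \theta_0=1/\mu_0.$$
By (8) and the Efron–Stein inequality, $\operatorname{Var}L(\theta_0)\prec1/(nq^2)$. So (16) gives
$$|\theta_*-\theta_0|\le(\log n)^Cn^{-1/2}q^{-2}.\tag{18}$$

The function $f$ is convex, and $L''\prec1$ by Lemma 2 and Cauchy's estimates. Thus $f-L+(\log n)^C(\theta-\theta_0)^2$ is convex. Put $\Delta=n^{-1/4}/q$. By Theorem 2 and (15), $f-L=O_{\mathbb P}(n^{-2/3})$ at $\theta_0$ and at $\theta_0\pm\Delta$. Convexity gives
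$$|(f-L)(\theta_*)-(f-L)(\theta_0)|\le\frac{|\theta_*-\theta_0|}{\Delta}\,O_{\mathbb P}\big(n^{-2/3}+(\log n)^C\Delta^2\big)=o_{\mathbb P}(n^{-2/3}).$$
Since $\widehat q/q\to1$, Theorem 2 at $\theta_0$, together with (15) and (17), completes the proof. For $\underline H$, omit $a$ and $\langle u\rangle$ from (16). ∎

## Appendix C. Proof of Theorem 3: Expansion of the statistic

Let $|\theta|\le1/q$ and $b=\beta-\theta$. Write $y=-\mathbf g(\nu)=\bar y\mathbf 1+\delta$, where $\bar y=-\nu$. Then $\langle\delta\rangle=0$ and $\|\delta\|_\infty\prec1/q$. Vector errors below are measured in $\|\cdot\|_2$.

Using $\phi(s)=s-s^2+O(s^3)$ and (2), the equation $F=0$ becomes
$$\zeta\mathbf 1=-\theta u+1/y+Sy-\beta^2y\,S(y^2)+O_\prec(q^{-4}+1/n).\tag{19}$$
To first order,
$$\zeta=\bar y+1/\bar y+O_\prec(q^{-2}),\qquad \delta=\bar y^2(\beta\bar y-\theta)u+O_\prec(q^{-2}).$$
These bounds hold for complex $\nu$, so they may be differentiated. It follows that $\nu_*=-1+O_\prec(q^{-2})$, that $L=\zeta(-1)+O_\prec(q^{-4})$, and that at $\nu_*$
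$$L=2+O_\prec(q^{-2}),\qquad y=\mathbf 1+bu+O_\prec(q^{-2}),\qquad \mathbf g'=\mathbf 1+(3\beta-2\theta)u+O_\prec(q^{-2}).\tag{20}$$
Define $\mathcal R$ by
$$L=2+b\langle u\rangle+b(b+\beta)\langle u^2\rangle-\beta^2+\mathcal R.$$

**The mean of $\mathcal R$.** At $\nu=-1$, averaging (19) gives
$$\zeta=2+b\langle u\rangle+\langle\delta^2\rangle-\langle\delta^3\rangle+\beta\langle u\delta\rangle-\beta^2+O_\prec(q^{-4}+1/n).$$
Equation (19) also gives
$$\delta=bu+b^2u^2+b\beta Xu+c\mathbf 1+O_\prec(q^{-3}+1/n),\qquad c\prec q^{-2}.$$
Therefore
$$\mathcal R\prec q^{-3}\big(|\langle u\rangle|+|\langle u^3\rangle|+|\langle u\,Xu\rangle|\big)+q^{-4}+1/n.$$
Each of the three averages has mean $O(1/q)$. By the Efron–Stein inequality, each has variance $O_\prec(1/n)$. So $\mathbb E\mathcal R\prec q^{-4}+1/n$.

**The variance of $\mathcal R$.** By (9), a variation $\dot F$ caused by changing $(S,V)$ moves $L$ at the rate $-\langle\omega\dot F\rangle$. Varying $\theta$ gives $L'(\theta)=-\langle\mathbf g'u\rangle\prec1/q$. Interpolating linearly between the two values of $(S,V)$ across a flip gives
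$$nD_{ij}L=\mathbf g_i'(\beta y_j-\theta)+\mathbf g_j'(\beta y_i-\theta)+O_\prec(q^{-3}).$$
By (20), this equals $2b+2b(b+\beta)(u_i+u_j)$, up to an error whose root mean square over $i,j$ is $O_\prec(q^{-3})$. The same is true of $nD_{ij}(L-\mathcal R)$. The Efron–Stein inequality gives $\operatorname{Var}\mathcal R\prec n^{-1}q^{-6}$.

**Conclusion.** Put $\ell_n=\mu_0/q$. By (20), $\theta_0=1/(2q)+O_\prec(q^{-3})$. Since $p$ is bounded away from one, $p/q^2=O(1/n)$. At $\theta_0$ we therefore have
$$\beta^2=q^{-2}+O(1/n),\qquad b(b+\beta)=\tfrac34q^{-2}+O_\prec(q^{-4}+1/n).$$
So $\ell_n=2+(\tfrac34-1+\tfrac12)q^{-2}+O_\prec(q^{-4}+1/n)$, as claimed.

By (16), (18) and $L'\prec1/q$,
$$\mu_*/q=\ell_n+\beta\langle u\rangle+\tfrac34q^{-2}\big(\langle u^2\rangle-\mathbb E\langle u^2\rangle\big)+O_{\mathbb P}\big((\log n)^C(n^{-1/2}q^{-3}+n^{-1})\big).$$
Dividing by $\widehat q/q=1+\beta\langle u\rangle/2+O_\prec(1/n)$ cancels the term $\beta\langle u\rangle$, within the same error. Finally,
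$$\langle u^2\rangle-\mathbb E\langle u^2\rangle=\frac1n\sum_i\sum_{j\ne k}x_{ij}x_{ik}+\beta\langle u\rangle.$$
The first term on the right is the centered count of two-edge paths. It has variance $(2+o(1))/n$ and is asymptotically normal when $np\to\infty$ (Janson, 1994). The second term is $o_{\mathbb P}(n^{-1/2})$. Combining this with Theorem 1, and absorbing the errors into $\xi_n$ and $\gamma_n$, proves the theorem. ∎

## Appendix D. Proof of Theorem 4: Concentration of $\underline v_1^\top\underline D\,\underline v_1$

Let $v_\alpha$ be the unit eigenvectors of $X$, and put $Y_\alpha=v_\alpha^\top\operatorname{diag}(u)v_\alpha$. We must bound $qY_1$. By passing to subsequences, we may treat three ranges separately.

**Case 1: $q^2<(\log n)^{C_0}$.** Bernstein's inequality bounds $\|\underline D\|$ by a power of $\log n$.

**Case 2: $(\log n)^{C_0}\le q^2\le n^{2/3}$.** Testing on $v_1$ gives $\lambda_1(M_{\pm1/q})\ge\lambda_1(X)\mp Y_1/q$. By Theorem 2 and (20),
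$$|Y_1|/q\le O_{\mathbb P}(n^{-2/3})+O_\prec(q^{-2}).$$
So $qY_1=O_{\mathbb P}((\log n)^C)$.

**Case 3: $q^2\ge n^{2/3}$.** We use He et al. (2025, Theorem 1.4(ii) and Corollary 1.5). Let $G$ be the resolvent of $X$, and let $m_{sc}$ be the semicircle Stieltjes transform. Fix $\epsilon,D>0$ and deterministic unit vectors $\mathbf x,\mathbf y$. With probability $1-O(n^{-D})$,
$$|\mathbf x^\top G\mathbf y-m_{sc}\,\mathbf x^\top\mathbf y|\le n^\epsilon\big((n\eta)^{-1/3}+q^{-1/3}\big),\qquad \max_\alpha|\mathbf x^\top v_\alpha|\le n^{-1/2+\epsilon},$$
for $|\operatorname{Re}z|\le3$ and $n^{-1+\epsilon}\le\eta\le1$.

Fix a small $\tau>0$. Let $|\operatorname{Re}z-2|\le n^{-2/3+\tau}$, $\eta\asymp n^{-2/3-\tau}$ and $\psi=n^{-1/3+2\tau}$. The bounds above, Lemma 6 and (20) give
$$|\mathbf x^\top G\mathbf y|\le C,\qquad |\operatorname{Im}\mathbf x^\top G\mathbf y|\le C\psi,$$
for $\mathbf x,\mathbf y$ among $\mathbf e$ and the coordinate vectors. By resolvent expansion, these bounds persist when two entries vary in $[x_-,x_+]$.

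Put $f_i=\operatorname{Im}G_{ii}$. Every derivative of $f_if_k$ of bounded order, in directions $\mathbf x\mathbf y^\top+\mathbf y\mathbf x^\top$ built from these vectors, is then $O(\psi^2)$. For distinct pairs $e,e'$, Taylor expansion gives
$$n^2\,\mathbb E[x_ex_{e'}f_if_k]=\mathbb E\Big[\Big(\partial_e\partial_{e'}+\frac\beta2(\partial_e^2\partial_{e'}+\partial_e\partial_{e'}^2)\Big)f_if_k\Big]+O(\psi^2/q^2).$$
Take $e=\{i,j\}$ and $e'=\{k,l\}$. Summing a first derivative $\partial_{ij}$ over $j$ gives $\sqrt n$ times a derivative in the direction $e_i\mathbf e^\top+\mathbf ee_i^\top$. Each first derivative therefore gains a factor $n^{-1/2}$ on averaging. Coinciding indices contribute $O(\psi^2/n)$ in total. Hence
$$\mathbb E\langle uf\rangle^2\le C\psi^2\big(n^{-1}+n^{-1/2}q^{-1}+q^{-2}\big)\le C\psi^2/q^2.$$
Equivalently, with $E=\operatorname{Re}z$, the sum
$$\sum_\alpha\frac{\eta^2}{(\lambda_\alpha-E)^2+\eta^2}\,Y_\alpha$$
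has $L^2$ norm $O(n^\tau/q)$.

Now take $\eta=n^{-2/3-\tau}$, $J=\lceil3/\tau\rceil$ and
$$\varphi(x)=\prod_{k=1}^J\frac{k^2\eta^2}{x^2+k^2\eta^2}.$$
By partial fractions, $\sum_\alpha\varphi(\lambda_\alpha-E)Y_\alpha$ also has $L^2$ norm $O(n^\tau/q)$. Its maximum over the $O(n^{2\tau})$ points $E\in\eta\mathbb Z$ with $|E-2|\le n^{-2/3+\tau}$ is therefore $O_{\mathbb P}(n^{2\tau}/q)$.

The $\mathrm{Airy}_1$ process is simple. So by Theorem 2, with probability tending to one, some such $E$ lies within $\eta$ of $\lambda_1$, and $\lambda_1-\lambda_2\ge n^{\tau/2}\eta$. For this $E$, $\varphi(\lambda_1-E)$ is bounded below and the other terms sum to $o(1/n)$. Thus $qY_1=O_{\mathbb P}(n^{2\tau})$, which proves the first claim.

For the second claim, let $q^2\ge n^{2/3+\epsilon}$. By Appendix B and (20), both versions of $\mu_1/q$ equal $\lambda_1(M_{\theta_0})+o_{\mathbb P}(n^{-2/3})$. By (15), both versions of $\lambda_1/q$ equal $\lambda_1(X)+o_{\mathbb P}(n^{-2/3})$. The first claim gives
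$$\lambda_1(M_{\theta_0})\ge\lambda_1(X)-\theta_0Y_1=\lambda_1(X)-o_{\mathbb P}(n^{-2/3}).$$
After centering at $2$ and scaling by $n^{2/3}$, both sides converge to $TW_1$. Two sequences that are ordered up to $o_{\mathbb P}(1)$ and have the same limit law differ by $o_{\mathbb P}(1)$. ∎

## Appendix E. Proof of Proposition 1: Consistency

Put $d=np$. All degrees are $O_{\mathbb P}(d)$ uniformly, and $\|A-\mathbb EA\|=O_{\mathbb P}(\sqrt d)$ (Benaych-Georges et al., 2020). By assortativity, the largest block probability lies on the diagonal, and it exceeds $p$ by at least $c\delta_n$. Testing on that block gives
$$\lambda_1(\widehat{\underline A})\ge cn\delta_n-O_{\mathbb P}(\sqrt d).$$
For $\mu\ge\sqrt d$ we have $\|B(\mu)-\widehat{\underline A}\|=O_{\mathbb P}(\sqrt d)$. By continuity, $\widehat{\underline H}$ has a real eigenvalue of size at least $cn\delta_n-O_{\mathbb P}(\sqrt d)$.

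On the other hand, take $y=d^{-1/2}\mathbf 1$ in (1) and use $\phi(s)\le s$. This gives $\rho(B(\mu))\le O_{\mathbb P}(\sqrt d)$ for all $\mu\ge\sqrt d$. Hence $\mu_*=O_{\mathbb P}(\sqrt d)$. Since $\widehat q=O_{\mathbb P}(\sqrt d)$ and $n\delta_n/\sqrt d\to\infty$, we conclude that $T_n\to\infty$. ∎
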